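\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\operatorname{id}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Ho}{\operatorname{Ho}}
\newcommand{\colim}{\operatorname{colim}}

\begin{document}

\title{The homotopy category of spaces is rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the left adjoint endofunctors of the homotopy category of spaces. We deduce that this category, with no extra structure, has only one model, and that its self-equivalences are trivial, as Grothendieck proposed in 1983. We also prove rigidity theorems for pointed, equivariant and parametrized spaces.
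\end{abstract}

\maketitle

\section{Introduction}

The realization theory of \cite{DKS} and \cite{BDG} starts from something that the homotopy category sees of a space, its $\Pi$-algebra, and recovers the space by an infinite sequence of obstruction problems. Biedermann's truncated resolution model structures \cite{Bie} turn the stages of such a sequence into a tower of homotopy categories. Behind this work lies the question of how much of a homotopy theory is determined by its homotopy category.

Stably there are good answers. Schwede \cite{Sch} proved that the stable homotopy category is \emph{rigid}: as a triangulated category it has only one model. Further rigidity theorems are in \cite{Roi} and \cite{Pat}, while the $E(n)$-local categories have algebraic models at large primes \cite{PP}. The known unstable results use much more than the homotopy category. The $\infty$-category of spaces has a universal property and no automorphisms \cite{TV}, \cite[5.1.5.6]{HTT}, and so has the system of homotopy categories of all diagrams of spaces \cite{Hel}, \cite{Cis1}. For the classical homotopy category $\cH$ itself, Grothendieck proposed in \cite[\S 28]{Gro}, as his ``inspiring assumption'', that every self-equivalence is uniquely isomorphic to the identity. We know of no earlier proof of this, nor of the rigidity of $\cH$.

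This article proves both. By Theorem \ref{rigid}, every model category whose homotopy category is equivalent to $\cH$ is Quillen equivalent to simplicial sets, and the given equivalence lifts. The equivalence is not required to preserve any structure. Theorem \ref{pointed} is the pointed version; there the uniqueness of models is proved for equivalences that respect suspension. Theorem \ref{diagrams} gives rigidity for diagrams of spaces over any small category, and hence for $G$-spaces with $G$ discrete, as well as for spaces over a fixed base.

All of this comes from Theorem \ref{watts}, an analogue for $\cH$ of the Eilenberg--Watts theorem on modules: every left adjoint functor $\cH\to\cH$ has the form
$$K\longmapsto (K\times Y_1)\sqcup(\pi_0K\times Y_0).$$
To prove it we use aspherical spaces as test objects in place of spheres. The idea of describing homotopy types by groups is due to Kan and Thurston \cite{KT} and to Baumslag, Dyer and Heller \cite{BDH}, and Lemma \ref{dense} is an easy consequence of their work. The main task is to control an unknown functor on aspherical spaces. We do this with wreath products, using a nonabelian form of Shapiro's lemma.

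\section{Aspherical spaces as test objects}

We write $\cS$ for the $\infty$-category of spaces, $\cH=\Ho(\cS)$, and $[X,Y]$ for the set of free homotopy classes. The category $\cH$ has products and coproducts and is cartesian closed. Connected spaces are nonempty, and a map is \emph{null} if it factors through a point. \emph{Aspherical} means equivalent to $BG$ for a discrete group $G$. For connected $Z$ the set $[Z,BG]$ consists of the conjugacy classes of homomorphisms $\pi_1Z\to G$.

\subsection{Acyclic maps}
A map of connected spaces is \emph{acyclic} if its homotopy fibre has the integral homology of a point. Acyclic maps are closed under composition and homotopy pullback. Part (i) of the next theorem is from \cite{KT}. For part (ii) see \cite[\S 3]{HH}; the pointed statement given there yields ours on passing to orbits of the fundamental group.

\begin{theorem}\label{KT}
\begin{enumerate}
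\item Every connected space receives an acyclic map from an aspherical space.
\item If $t\colon A\to K$ is acyclic, then $t^*\colon[K,Z]\to[A,Z]$ is injective for every $Z$. Its image consists of the maps that kill the kernel of $\pi_1t$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{dense}
A family of maps $\varphi\colon[A,Z]\to[A,Z']$, natural in the aspherical space $A$, is induced by a unique element of $[Z,Z']$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected. Choose an acyclic map $t\colon A\to Z$ with $A$ aspherical. If $\gamma\colon S^1\to A$ is a loop with $t\gamma$ null, then $\varphi(t)\gamma=\varphi(t\gamma)$ is null, by naturality for $S^1\to *$. So $\varphi(t)=ut$ for a unique $u\in[Z,Z']$.

Let $a\colon A'\to Z$ be any map with $A'$ aspherical. Applying \ref{KT}(i) to the homotopy pullback $A'\times_ZA$ gives an aspherical $A''$, an acyclic map $s\colon A''\to A'$ and a map $b\colon A''\to A$ with $as=tb$. Then $\varphi(a)s=\varphi(t)b=uas$, and so $\varphi(a)=ua$.
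\end{proof}

\subsection{Natural maps}

\begin{lemma}\label{orbit}
An additive map $\gamma\colon\Z G\to\Z G$ with $\gamma(m)\in Gm$ for all $m$ is left multiplication by a unique element of $G$.
\end{lemma}

\begin{proof}
Put $g=\gamma(1)\in G$. For $h\in G\smallsetminus\{1\}$ we have $\gamma(h)\in G$ and $g+2\gamma(h)\in G(1+2h)$. Hence $\gamma(h)=gh$.
\end{proof}

Choosing a point in each component gives a map $\pi_0K\to K$ which is natural in $K\in\cH$. We call the composite $K\times Y\to\pi_0K\to K$ the \emph{collapse}. The next lemma is related to the characterization of inner automorphisms by naturality in \cite{Ber}.

\begin{lemma}\label{natural}
Let $Y$ be connected. The only maps $K\times Y\to K$ that are natural in $K\in\cH$ are the projection and the collapse.
\end{lemma}

\begin{proof}
Let $z$ be natural. By naturality for $*\to BG$, the map $z_{BG}$ is null on $Y$. So it is given by an endomorphism $z_G$ of $G$, defined up to conjugation. If $z_\Z$ is multiplication by $d$, then $z_G(g)$ is conjugate to $g^d$ for all $G$ and $g$. On the centre of the integral Heisenberg group this means that $z$ is multiplication by $d$ and also by $d^2$, since the centre is generated by a commutator. So $d=0$ or $d=1$.

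If $d=0$, every $z_G$ is trivial. If $d=1$, apply $z$ to $\Z G\rtimes G$. By \ref{orbit} we can choose a representative that fixes $\Z G$ pointwise. It induces the identity on the quotient $G$, which acts faithfully on $\Z G$. So $z_G$ is inner.

This proves the claim for aspherical $K$. If $t\colon A\to K$ is acyclic, so is $t\times\id_Y$, and \ref{KT} gives the claim for connected $K$. The general case follows by restricting to components.
\end{proof}

\subsection{Wreath products}

\begin{definition}
A group $G$ acts on the product $X^G$ by permuting the factors. We call these permutations \emph{shifts}. The \textbf{wreath product} $X\wr G$ is the homotopy orbit space. It comes with a fibre sequence
$$X^G\xrightarrow{\ j\ }X\wr G\xrightarrow{\ q\ }BG,$$
in which $j$ is a $G$-covering whose deck transformations are the shifts. The diagonal $X\to X^G$ induces a map $\delta\colon X\times BG\to X\wr G$ over $BG$.
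\end{definition}

\begin{remark}\label{shapiro}
The space of sections of $q$ is $(X^G)^{hG}\simeq X$. So if $X$ is connected, exactly one class in $[BG,X\wr G]$ lies over the identity of $BG$.
\end{remark}

\begin{lemma}\label{split}
Let $Y\xrightarrow{f}Z\xrightarrow{r}Y$ be maps of connected spaces with $rf\simeq\id$. Let $\rho\colon Z\to BG$ be a map with $\rho f$ null, and let $G_0$ be the image of $\pi_1\rho$. If the two maps
$$\delta(\id,\rho),\ \delta(fr,\rho)\colon Z\to Z\wr G$$
are homotopic, then $(\rho,r)\colon Z\to BG_0\times Y$ is an equivalence.
\end{lemma}

\begin{proof}
Let $p\colon\widetilde Z\to Z$ be the $G$-covering classified by $\rho$. The map $\delta(u,\rho)$ is covered by the $G$-map $\widetilde Z\to Z^G$ all of whose components are $up$. Any other $G$-map covering it differs from this one by an automorphism of $\widetilde Z$ over $Z$, which does not change $up$. Lifting the given homotopy therefore shows that $p\simeq frp$.

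A component $Z_0$ of $\widetilde Z$ is the homotopy fibre of $Z\to BG_0$. Since $p$ is injective on homotopy groups, so is $rp\colon Z_0\to Y$. This map has a homotopy section, because $f$ lifts to $Z_0$. So it is an equivalence, and $(\rho,r)$ is an equivalence on fibres over $BG_0$.
\end{proof}

\section{Adjoint functors on the homotopy category}

This section is devoted to the following theorem. No lift of the functor to a model is assumed.

\begin{theorem}\label{watts}
A functor $T\colon\cH\to\cH$ has a right adjoint if and only if there are spaces $Y_0$, $Y_1$ and a natural isomorphism
$$T(K)\cong(K\times Y_1)\sqcup(\pi_0K\times Y_0).$$
\end{theorem}

The displayed functor has the right adjoint $X\mapsto\map(Y_1,X)\times[Y_0,X]$. For the converse we fix $T$ with right adjoint $U$ and put $Y=T(*)$. Then $U$ preserves products, and $\pi_0UX=[Y,X]$.

\subsection{Components}

\begin{lemma}\label{components}
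\begin{enumerate}
\item A Boolean ring object in $\cH$, with or without unit, is discrete.
\item If $K$ is connected, then $TK\to Y$ is bijective on $\pi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By translation every component is equivalent to the component $V$ of zero. The multiplication $V\times V\to V$ is null on both axes, so it is trivial on homotopy groups. Its restriction to the diagonal is the identity. Hence $V$ is contractible.

(ii) By (i), $U(\mathbb F_2)$ is discrete. So $[TK,\mathbb F_2]=[K,U\mathbb F_2]=[Y,\mathbb F_2]$.
\end{proof}

For a component $Y_\alpha$ of $Y$ let $T_\alpha K$ be the part of $TK$ lying over it. Consider the components of $U(X\sqcup *)$ given by the maps $Y\to X\sqcup *$ that send $Y_\alpha$ to $X$ and the rest of $Y$ to $*$. By \ref{components}(ii) their union represents $K\mapsto[T_\alpha K,X]$. So $T=\bigsqcup T_\alpha$ and each $T_\alpha$ has a right adjoint. \emph{For the rest of this section we therefore assume that $Y$ is connected.}

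We write $U_fX$ for the component of $UX$ given by $f\in[Y,X]$. If $X$ is connected and $f$ is null we write $U_0X$. For connected $K$ the space $TK$ is connected, and $*\to K\to *$ induces maps
$$Y\xrightarrow{f_K}TK\xrightarrow{\ r\ }Y.$$
Under the adjunction, $[K,U_fX]$ is the set of $u\in[TK,X]$ with $uf_K=f$. The null map corresponds to $fr$.

Let $X$ be connected, $f\in[Y,X]$, and $G$ a group. Write $f^G\colon Y\to X^G$ for the map with all components $f$, and put
$$V=U_fX,\qquad E=U_{jf^G}(X\wr G).$$
Since $U$ preserves products, $j$ and $q$ induce maps
\begin{equation}\label{sequence}
V^G\xrightarrow{\ \iota\ }E\longrightarrow U_0BG
\end{equation}
whose composite is null. We take the base point of $V^G$ on the diagonal.

\begin{lemma}\label{covering}
\begin{enumerate}
\item The map $\iota$ is injective on all homotopy groups.
\item For $k\ge1$ the image of $\pi_k\iota$ is the kernel of $\pi_kE\to\pi_kU_0BG$.
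\item For each shift $\sigma$ we have $\iota\sigma\simeq\iota$. The track of the base point under such a homotopy gives $\tau_\sigma\in\pi_1E$ with $\tau_\sigma\,\iota(x)\,\tau_\sigma^{-1}=\iota(\sigma x)$ for all $x\in(\pi_1V)^G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two maps from a connected space to $X^G$ that become homotopic in $X\wr G$ differ, up to homotopy, by a shift. The map $f^G$ is fixed by all shifts.

(i) Let $u\colon TS^k\to X^G$ be adjoint to a sphere that becomes null in $E$. Then $ju=jf^Gr$. So $u=f^Gr$ and the sphere is null.

(ii) Map a wedge $K$ of $k$-spheres to $E$, with one sphere for each element of the kernel. The adjoint $TK\to X\wr G$ is null in $BG$, so it lifts to $X^G$. The lift restricts to $f^G$ on $Y$. Thus $K\to E$ factors through $\iota$ up to free homotopy. So the image of $\pi_k\iota$ contains the translate of the kernel by a single element of $\pi_1E$. The kernel is invariant under $\pi_1E$.

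(iii) This follows from $j\sigma\simeq j$.
\end{proof}

\subsection{The circle}

\begin{lemma}\label{circle}
Either $r\colon TS^1\to Y$ is an equivalence, or there is a map $\rho\colon TS^1\to S^1$, null on $Y$, such that $(\rho,r)\colon TS^1\to S^1\times Y$ is an equivalence.
\end{lemma}

\begin{proof}
In \eqref{sequence} take $X=TS^1$, $f=f_{S^1}$ and $G=\Z$. Let $\sigma$ be a generating shift and $\tau=\tau_\sigma$. Every $x\in(\pi_1V)^\Z$ can be written as $y\,\sigma(y)^{-1}$: choose one coordinate of $y$ and solve for the others recursively. Then
$$\iota(x)\tau=\iota(y)\,\tau\,\iota(y)^{-1}.$$
By \ref{covering}(ii), every element of $\pi_1E$ with the same image as $\tau$ in $\pi_1U_0S^1$ is therefore conjugate to $\tau$. The group $\pi_1U_0S^1$ is abelian, since $U_0S^1$ is an $H$-space. So exactly one free homotopy class of loops in $E$ lies over the image of $\tau$.

Let $\rho'\colon TS^1\to S^1$ be adjoint to that image. It is null on $Y$. Both $\delta(\id,\rho')$ and $\delta(fr,\rho')$ restrict to $jf^\Z$ on $Y$ and lie over $\rho'$. Hence they are homotopic. By \ref{split}, $TS^1\simeq BG_0\times Y$ for a subgroup $G_0$ of $\Z$, which gives the two cases.
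\end{proof}

\begin{definition}
We call $T$ \textbf{degenerate} in the first case of \ref{circle}. Equivalently, every $U_fX$ is simply connected.
\end{definition}

Put $\Pi(G)=\pi_1U_0BG$. This is a product-preserving endofunctor of the category of groups and conjugacy classes of homomorphisms. If $T$ is nondegenerate, \ref{circle} gives a natural bijection
\begin{equation}\label{classes}
[S^1,U_0BG]\cong[S^1,BG]
\end{equation}
between the conjugacy classes of $\Pi(G)$ and those of $G$. It matches the trivial classes.

\begin{lemma}\label{theta}
If $T$ is nondegenerate, there are isomorphisms $\theta_G\colon\Pi(G)\to G$ which are natural up to conjugation.
\end{lemma}

\begin{proof}
If $M$ is abelian, then $U_0BM$ is an $H$-space and \eqref{classes} identifies $\Pi(M)$ with $M$. The identification is additive, by naturality for the addition $M\times M\to M$.

Let $M=\Z G$ and $\widehat G=M\rtimes G$. After choosing representatives we have a sequence
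$$1\to M\to\Pi(\widehat G)\to\Pi(G)\to1.$$
It is exact on the left by \eqref{classes}, and on the right because $\widehat G\to G$ splits. It is exact in the middle by the argument for \ref{covering}(ii), applied to the covering $BM\to B\widehat G$.

Thus $\Pi(G)$ acts on $M$ by conjugation. By \eqref{classes}, two elements of $M$ are conjugate in $\Pi(\widehat G)$ exactly when they are conjugate in $\widehat G$. So $\Pi(G)$ and $G$ have the same orbits on $M$. By \ref{orbit} the action is through a homomorphism $\theta_G\colon\Pi(G)\to G$. It is surjective, because the orbit of $1$ is all of $G$.

A homomorphism $\varphi\colon G\to G'$ induces $\widehat\varphi\colon\widehat G\to\widehat G'$. Choose a representative of $\Pi(\widehat\varphi)$ whose restriction to $M$ is $\Z\varphi$. On the quotients it induces a representative $\psi$ of $\Pi(\varphi)$ with $\Z\varphi(\gamma\cdot m)=\psi(\gamma)\cdot\Z\varphi(m)$. Taking $m=1$ gives $\varphi\theta_G=\theta_{G'}\psi$. So $\theta$ is natural.

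By \eqref{classes}, $\theta$ now induces a natural self-map of $[S^1,BG]$. By Yoneda's lemma it has the form $g\mapsto g^d$. Since $\theta_\Z$ is surjective, $d=\pm1$. So only the trivial class maps to the trivial class, and $\theta_G$ is injective.
\end{proof}

\subsection{Aspherical spaces}

\begin{lemma}\label{higher}
If $T$ is degenerate, every $UX$ is discrete. If $T$ is nondegenerate, every $U_0BG$ is aspherical.
\end{lemma}

\begin{proof}
Fix $k\ge2$ and put $T'=T(-\times S^{k-1})$. Its right adjoint is $U'=\map(S^{k-1},U-)$, and $T'(*)$ is connected. So the preceding lemmas apply to $T'$. For a connected space $V$, the component of the constant maps in $\map(S^{k-1},V)$ has fundamental group $\pi_kV\rtimes\pi_1V$. For $V=U_0BG$ this component is $U'_0BG$.

Suppose that $T$ is degenerate. Then $\pi_1U'_0BG=\pi_kU_0BG$ is abelian for every $G$. By \ref{theta}, $T'$ is degenerate. Hence $\pi_kU_fX=0$ for all $X$ and $f$.

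Suppose that $T$ is nondegenerate. Since $U$ is a natural retract of $U'$, so is $T'$. By \eqref{classes} the inclusion and the retraction give natural self-maps $g\mapsto g^d$ and $g\mapsto g^{d'}$ of $[S^1,BG]$, with $dd'=1$. So the retraction $\pi_1U'_0BG\to\pi_1U_0BG$ has trivial kernel. This kernel is $\pi_kU_0BG$.
\end{proof}

For nondegenerate $T$ we now use $\theta$ to identify $U_0BG$ with $BG$, naturally in $\cH$. The adjoint of this identification is a natural map $\varepsilon\colon TBG\to BG$ which is null on $Y$.

\begin{lemma}\label{aspherical}
If $T$ is nondegenerate, then $(\varepsilon,r)\colon TBG\to BG\times Y$ is an equivalence for every $G$.
\end{lemma}

\begin{proof}
Put $Z=TBG$. In \eqref{sequence} take $X=Z\times S^1$ and $f=(f_{BG},0)$. We first show that $E\simeq V\wr G$ over $BG$.

The projection $X\to S^1$ gives a commutative diagram in $\cH$:
$$\xymatrix{V^G\ar[r]^\iota\ar[d]&E\ar[r]\ar[d]&BG\ar@{=}[d]\\
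B(\Z^G)\ar[r]&B(\Z^G\rtimes G)\ar[r]&BG.}$$
The left map is a product of copies of the projection $V=U_{f_{BG}}Z\times S^1\to S^1$. So it induces a surjection $(\pi_1V)^G\to\Z^G$ that commutes with the shifts. Represent the middle map by a homomorphism $\pi_1E\to\Z^G\rtimes G$ extending this surjection. Then the image of $\tau_\sigma$ acts on $\Z^G$ as $\sigma$. Conjugation identifies the quotient $G$ with the group of shifts of $\Z^G$. Hence the images of the $\tau_\sigma$ in $G$ run through $G$ exactly once.

In particular the $G$-covering $\widetilde E$ classified by $E\to BG$ is connected. By \ref{covering}(i) and (ii), $\iota$ lifts to an equivalence $V^G\simeq\widetilde E$. Lifting the homotopy in \ref{covering}(iii) shows that $\sigma$ corresponds, up to homotopy, to the deck transformation given by $\tau_\sigma$. Let $\pi\colon\widetilde E\to V$ correspond to one of the projections. It determines a $G$-map $\widetilde E\to V^G$, whose components are the composites of $\pi$ with the deck transformations. Up to homotopy these are all the projections, each taken once. So this $G$-map is an equivalence, and $E\simeq V\wr G$ over $BG$.

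By \ref{shapiro}, only one class in $[BG,E]$ lies over the identity of $BG$. By adjunction, only one class in $[Z,X\wr G]$ lies over $\varepsilon$ and restricts to $jf^G$ on $Y$. Both $\delta((\id,0),\varepsilon)$ and $\delta(fr,\varepsilon)$ have these properties. Projecting to $Z\wr G$ and applying \ref{split}, we get $Z\simeq BG_0\times Y$, where $G_0$ is the image of $\pi_1\varepsilon$.

Finally, $\varepsilon$ factors through $BG_0$ by a map that is null on $Y$. So its adjoint, the identity of $BG$, factors through $U_0BG_0=BG_0\to BG$. Hence $G_0=G$.
\end{proof}

\begin{proof}[Proof of \ref{watts}]
We have reduced to connected $Y$. If $T$ is degenerate, then $UX=[Y,X]$ by \ref{higher}, and so $TK\cong\pi_0K\times Y$. Otherwise \ref{aspherical} gives bijections
$$[A,UX]\cong[A\times Y,X]\cong[A,\map(Y,X)],$$
natural in $X$ and in the aspherical space $A$. By \ref{dense} they come from a natural isomorphism $U\cong\map(Y,-)$. So $TK\cong K\times Y$.
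\end{proof}

\section{Models of unstable homotopy categories}

\begin{definition}
A \textbf{model} of a category $\mathcal K$ is a locally small $\infty$-category $\cC$ with small limits and colimits, together with an equivalence of categories $\Phi\colon\Ho(\cC)\to\mathcal K$.
\end{definition}

The $\infty$-category underlying a model category has small limits and colimits \cite[Chapter 7]{Cis2}. Some condition of this kind is needed, since $\mathcal K$ is its own homotopy category. For $X\in\cC$ we write $K\otimes X$ for the colimit of the constant $K$-diagram. The functor $-\otimes X$ is left adjoint to $\map_\cC(X,-)$. In the proofs we use $\Phi$ to identify $\Ho(\cC)$ with $\mathcal K$.

\subsection{Spaces}

\begin{theorem}\label{rigid}
Let $(\cC,\Phi)$ be a model of $\cH$ with terminal object $*$. Then $\map_\cC(*,-)\colon\cC\to\cS$ is an equivalence of $\infty$-categories, and the induced functor on homotopy categories is uniquely isomorphic to $\Phi$. In particular:
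\begin{enumerate}
\item A model category whose homotopy category is equivalent to $\cH$ is Quillen equivalent to simplicial sets.
\item Every self-equivalence of $\cH$ is uniquely isomorphic to the identity.
\end{enumerate}
\end{theorem}

After \ref{watts} it remains to exclude the degenerate case. Let $D=S^1\times S^1$, with generating loops $x$ and $y$. Let $D'=B\Sigma_3$ and let $c$ be a $3$-cycle. Define $u,v\colon D\to D'$ on fundamental groups by
$$u(x)=u(y)=v(x)=c,\qquad v(y)=c^{-1}.$$
Then $ux=vx$ and $uy=vy$ in $\cH$, because $c$ is conjugate to $c^{-1}$.

\begin{lemma}\label{test}
There is no map $e\colon Z\to D$ in $\cH$ with $Z$ connected and $ue=ve$ through which both $x$ and $y$ factor.
\end{lemma}

\begin{proof}
Such a map would be surjective on $\pi_1$, since $\pi_1D$ is abelian. So $u$ and $v$ would be conjugate. But $v(xy)=1\ne u(xy)$.
\end{proof}

\begin{proof}[Proof of \ref{rigid}]
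The functor $TK=K\otimes *$ on $\cH$ has the right adjoint $\Gamma=\map_\cC(*,-)$, and $T(*)=*$. By \ref{watts} it is isomorphic to the identity or to $\pi_0$.

Suppose that it is $\pi_0$. Then $\Gamma D$ and $\Gamma D'$ are contractible. Let $Z$ be the equalizer in $\cC$ of representatives of $u$ and $v$. Then $\Gamma Z$ is contractible, so $Z$ is connected. Every map to $D$ that equalizes $u$ and $v$ in the homotopy category factors through $Z$. This contradicts \ref{test}.

So $T$ is isomorphic to the identity. The unit and counit of the adjunction between $-\otimes *$ and $\Gamma$ are then invertible in the homotopy categories, and hence are equivalences. Thus $\Gamma$ is an equivalence inducing $\Phi$. The isomorphism is unique by \ref{natural} with $Y=*$.

For (i), a cosimplicial frame on a cofibrant replacement of the terminal object gives a left Quillen functor from simplicial sets with derived functor $-\otimes *$, see \cite[Chapter 5]{Hov}. For (ii) take $\cC=\cS$.
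\end{proof}

\subsection{Pointed spaces}
Let $\cH_*=\Ho(\cS_*)$ be the homotopy category of all pointed spaces. A model of it has a zero object, and hence a suspension functor $\Sigma$.

\begin{theorem}\label{pointed}
Let $(\cC,\Phi)$ be a model of $\cH_*$ and let $S=\Phi^{-1}(S^0)$.
\begin{enumerate}
\item Suppose that $\Phi(\Sigma^kS)\cong S^k$ for all $k\ge1$, as is the case if $\Phi$ commutes with suspension. Then $\map_\cC(S,-)\colon\cC\to\cS_*$ is an equivalence inducing $\Phi$.
\item Every self-equivalence of $\cH_*$ is isomorphic to the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
For (ii) we take $\cC=\cS_*$ with an arbitrary $\Phi$. In both cases put $LK=K\otimes S$ and $\Gamma=\map_\cC(S,-)$. These are adjoint functors between $\cH$ and $\cH_*$.

The object $S^0=\mathbb F_2$ of $\cH_*$ is a Boolean ring without unit. By \ref{components}(i), $\Gamma S^0$ is discrete. It follows that $LK\to L(\pi_0K)=(\pi_0K)_+$ is bijective on $\pi_0$. So there is a natural splitting
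$$LK=L_0K\vee(L_1K)_+,$$
where $L_0K$ is the component of the base point. The functor $L_1\colon\cH\to\cH$ has a right adjoint, namely the complement of the base component in $\Gamma(X_+)$. The functor $L_0\colon\cH\to\cH_*$ has a right adjoint $\Theta$, where $\Theta X$ is the component of $\Gamma(X\vee S^0)$ given by the added point.

We have $L_1(*)=*$. If $L_1$ were degenerate, the equalizer in $\cC$ of $u_+$ and $v_+$ would have exactly one component over $D$, contradicting \ref{test}. By \ref{watts}, $L_1$ is therefore the identity. So $\Gamma X\cong X\times\Theta X$ in $\cH$, naturally in $X\in\cH_*$.

We claim that $\Theta X$ is contractible. In case (i) the functor $\pi_k\Gamma$ is represented by $S^k$, with a universal element $w\in\pi_k\Gamma S^k\cong\Z\times\pi_k\Theta S^k$. Let $w_1$ be its first coordinate. The elements of this group are the images of $w$ under the maps of degree $d$, and their first coordinates are $dw_1$. So $w_1=\pm1$, the projection to $\Z$ is bijective, and $\pi_k\Theta S^k$ is trivial. Every element of $\pi_k\Gamma X$ is an image of $w$, so $\pi_k\Theta X$ is trivial for all $X$. In case (ii), $S$ is discrete by \ref{components}(i) and has two endomorphisms, so $S=S^0$. For connected $K$ the space $LK=\Phi(K_+)$ is then not a nontrivial wedge. So $L_0K=*$, and the claim follows.

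We now have equivalences $\lambda_X\colon\Gamma X\to X$, natural up to free homotopy. It remains to make them natural up to pointed homotopy. Let $F$ be free of rank two and fix a pointed representative of $\lambda_{BF}$. The centralizer of $F$ in $\pi_1X*F$ is trivial. So $\lambda_{X\vee BF}$ has a unique pointed representative compatible with that of $\lambda_{BF}$ on $\pi_1$. These representatives are natural in $X$, since the two composites in a naturality square differ by an element centralizing $F$. The composite
$$\Gamma X\to\Gamma(X\vee BF)\to X\vee BF\to X$$
is then natural in $\cH_*$ and freely homotopic to $\lambda_X$. Thus the right adjoint $\Gamma\colon\cC\to\cS_*$ induces the equivalence $\Phi$, and so it is an equivalence.
\end{proof}

We do not know whether the hypothesis on spheres in (i) can be dropped.

\subsection{Diagrams of spaces}
For a small $\infty$-category $I$ let $\cP(I)$ be the $\infty$-category of presheaves of spaces. We write $y_i$ for the representable presheaves and $e_i$ for evaluation at $i$.

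\begin{theorem}\label{diagrams}
Let $\cC$ be a model of $\Ho(\cP(I))$, and let $J\subset\cC$ be the full subcategory on the objects $y_i$. Then $\cC\simeq\cP(J)$, and corresponding mapping spaces of $\cC$ and $\cP(I)$ are equivalent. If $I$ is an ordinary category or a space, then $\cC\simeq\cP(I)$.
\end{theorem}

This covers cosimplicial spaces with the Reedy structure, spaces over a fixed base, and, by Elmendorf's theorem \cite{Elm}, genuine $G$-spaces for discrete $G$. We do not know whether $J\simeq I$ for every small $\infty$-category $I$.

Put $\cX=\cP(I)$. Below, $K\otimes X$ is formed in $\cC$ and $K\times X$ in $\cX$.

\begin{lemma}\label{tensor}
Let $Q\colon\cX\to\cS$ preserve colimits and let $X\in\cX$.
\begin{enumerate}
\item There is a unique map $\kappa\colon Q(K\otimes X)\to K$, natural in $K\in\cH$, which together with $Q(K\otimes X)\to QX$ gives an isomorphism $Q(K\otimes X)\cong K\times QX$.
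\item These maps are compatible with morphisms $X\to X'$ and with natural transformations $Q\to Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be right adjoint to $Q$. The functor $TK=Q(K\otimes X)$ on $\cH$ has the right adjoint $UK=\map_\cC(X,RK)$. Fix a component $Y$ of $T(*)=QX$ and let $T_Y$ be the corresponding summand of $T$. For connected $K$, let $n\in[X,RK_+]=[QX,K_+]$ send $Y$ to a point of $K$ and the rest to the added point. On connected spaces $L$, the component $U_n(K_+)$ represents the maps $T_YL\to K$ that are null on $Y$.

Let $Z$ be the equalizer in $\cC$ of $Ru_+$ and $Rv_+$. Define $\bar x\colon S^1\times X\to RD_+$ by requiring its adjoint $S^1\times QX\to D_+$ to be $x$ on $S^1\times Y$ and the added point elsewhere. Define $\bar y$ in the same way. Both lift to $Z$. Say that $z\in[X,Z]$ has \emph{type $x$} if it is the restriction of a lift of $\bar x$, and likewise for $y$. Classes of both types exist, and they lie over $n$.

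No class $z$ has both types. Otherwise consider the component of $z$ in $\map_\cX(X,Z)$. It maps to $\map(QX,D_+)$, and then to $D$ by evaluation at a point of $Y$. This map would contradict \ref{test}.

(i) If $T_Y$ were degenerate, $U_n(D_+)$ and $U_n(D'_+)$ would be contractible. Then exactly one class in $[X,Z]$ would lie over $n$, which we have just excluded. So \ref{watts} gives $\kappa$, and \ref{natural} gives its uniqueness.

(ii) Use primes for the data attached to $Q'$ and $X'$. By \ref{natural}, the composite of $T_YK\to T'K$ with $\kappa'$ is either $\kappa$ or the collapse. Suppose that it is the collapse.

Let $\chi\in[X,R\{0,1\}]$ be the characteristic function of $Y$. Collapsing $K\times\{0\}$ to the added point gives natural maps
$$R'K\times R\{0,1\}\to R(K\times\{0,1\})\to RK_+.$$
Let $Z'$ be the equalizer in $\cC$ of $R'u$ and $R'v$. Choose homotopies in $\cC$ for the naturality squares of $u$ and $v$. They give a map $m\colon Z'\times R\{0,1\}\to Z$. For $z'\in[X',Z']$ put $w(z')=m(z'|_X,\chi)$.

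The maps $S^1\times X'\to R'D$ given by $x$ and $y$ on all of $Q'X'$ lift to $Z'$. Let $z'_x,z'_y\in[X',Z']$ be the restrictions of such lifts. Both lie over the null class in $[Q'X',D]$. The class $w(z'_x)$ has type $x$ and $w(z'_y)$ has type $y$, so they differ.

On the other hand, over the null class $w$ is the map on $\pi_0$ of homotopy equalizers induced by a map of diagrams of connected spaces
$$\big(U'_0D\rightrightarrows U'_0D'\big)\longrightarrow\big(U_n(D_+)\rightrightarrows U_n(D'_+)\big).$$
The map $U'_0D'\to U_n(D'_+)$ represents restriction along $T_YL\to T'L$, so it is null by our supposition. Every component of the first equalizer is represented by one fixed point $a\in U'_0D$ and a path in $U'_0D'$ between the two images of $a$. All these paths have homotopic images in $U_n(D'_+)$. So $w(z'_x)=w(z'_y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{diagrams}]
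For $Q=\colim$, the map $\kappa$ is adjoint to a map from $K\otimes X$ to the constant presheaf $K$. Together with $K\otimes X\to X$ it gives a map
\begin{equation}\label{tensors}
K\otimes X\to K\times X
\end{equation}
in the homotopy category. It is natural in $K$, and in $X$ by \ref{tensor}(ii). Applying \ref{tensor} to $e_i\to\colim$ shows that it is an isomorphism. Passing to right adjoints identifies the mapping spaces of $\cC$ and $\cX$. In particular $\Gamma_i=\map_\cC(y_i,-)$ agrees with $e_i$ on homotopy categories.

Consider the canonical map
$$K\times\Gamma_iX\to\Gamma_i(K\otimes X)\cong K\times\Gamma_iX.$$
Its second component is the projection, by naturality for $K\to *$. On $K\times\{a\}$, for $a\colon y_i\to X$, it is the unit $K\to\Gamma_i(K\otimes y_i)$ followed by the map induced by $a$. By the naturality of \eqref{tensors}, its first component there is the identity of $K$. By \ref{natural} the first component is the projection. So the canonical map is an equivalence.

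Let $R_i$ be right adjoint to $e_i$. For a space $M$ the counit gives a map $\map_\cC(X,R_iM)\to\map(\Gamma_iX,M)$. On homotopy classes of maps from $K$ it induces the bijection
$$[K\otimes X,R_iM]\cong[\Gamma_i(K\otimes X),M]\cong[K\times\Gamma_iX,M].$$
So it is an equivalence. Thus $\Gamma_i$ has a right adjoint as a functor of $\infty$-categories, and it preserves colimits.

If the objects of a small full subcategory $J$ corepresent colimit-preserving functors, then the induced functor $\cP(J)\to\cC$ is fully faithful \cite[5.1.6.10]{HTT}. Here its right adjoint is conservative, because the $e_i$ jointly detect isomorphisms. So $\cP(J)\simeq\cC$.

If $I$ is an ordinary category, the mapping spaces of $J$ are discrete, and $J\simeq\Ho(J)\simeq I$. If $I$ is a space, then $\Ho(J)$ is a groupoid and $J$ is a space. By \eqref{tensors} the constant presheaf functors of $\cP(J)$ and $\cP(I)$ agree on homotopy categories. So do their left adjoints, and evaluating these on the terminal object gives $J\simeq I$.
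\end{proof}

\begin{thebibliography}{BDG}

\bibitem[BDH]{BDH} G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980).

\bibitem[Ber]{Ber} G. M. Bergman, \emph{An inner automorphism is only an inner automorphism, but an inner endomorphism can be something strange}, Publ. Mat. 56 (2012).

\bibitem[Bie]{Bie} G. Biedermann, \emph{Truncated resolution model structures}, J. Pure Appl. Algebra 208 (2007).

\bibitem[BDG]{BDG} D. Blanc, W. G. Dwyer and P. G. Goerss, \emph{The realization space of a $\Pi$-algebra: a moduli problem in algebraic topology}, Topology 43 (2004).

\bibitem[Cis1]{Cis1} D.-C. Cisinski, \emph{Propri\'et\'es universelles et extensions de Kan d\'eriv\'ees}, Theory Appl. Categ. 20 (2008).

\bibitem[Cis2]{Cis2} D.-C. Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge University Press, 2019.

\bibitem[DKS]{DKS} W. G. Dwyer, D. M. Kan and C. R. Stover, \emph{An $E^2$ model category structure for pointed simplicial spaces}, J. Pure Appl. Algebra 90 (1993).

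\bibitem[Elm]{Elm} A. D. Elmendorf, \emph{Systems of fixed point sets}, Trans. Amer. Math. Soc. 277 (1983).

\bibitem[Gro]{Gro} A. Grothendieck, \emph{Pursuing stacks}, manuscript, 1983, arXiv:2111.01000.

\bibitem[HH]{HH} J.-C. Hausmann and D. Husemoller, \emph{Acyclic maps}, Enseign. Math. 25 (1979).

\bibitem[Hel]{Hel} A. Heller, \emph{Homotopy theories}, Mem. Amer. Math. Soc. 383 (1988).

\bibitem[Hov]{Hov} M. Hovey, \emph{Model categories}, American Mathematical Society, 1999.

\bibitem[KT]{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976).

\bibitem[Lur]{HTT} J. Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem[Pat]{Pat} I. Patchkoria, \emph{Rigidity in equivariant stable homotopy theory}, Algebr. Geom. Topol. 16 (2016).

\bibitem[PP]{PP} I. Patchkoria and P. Pstr\c{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

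\bibitem[Roi]{Roi} C. Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. 11 (2007).

\bibitem[Sch]{Sch} S. Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. 166 (2007).

\bibitem[TV]{TV} B. To\"en and G. Vezzosi, \emph{Segal topoi and stacks over Segal categories}, arXiv:math/0212330.

\end{thebibliography}

\end{document}
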